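\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\SL}{\mathrm{SL}}
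\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ssum}{\sideset{}{^*}\sum}
\newcommand{\mt}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Factorization of Katz $p$-adic $L$-functions]{Theta series and the factorization of Katz $p$-adic $L$-functions for CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We factor the cyclotomic restriction of Katz's $p$-adic $L$-function of a CM field $K$ as a product of two Deligne--Ribet $p$-adic $L$-functions of its maximal real subfield $F$, assuming Leopoldt's conjecture for $F$ at $p$. Here $p$ is an odd prime, and the Katz function is attached to any $p$-ordinary CM type and to the base change of any totally even character of $F$ of finite order. This extends Gross's theorem for imaginary quadratic fields. The result is unconditional when $F$ is abelian over $\Q$, and so for every quartic CM field.

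The proof needs no special units. Dividing an Eisenstein series by theta series of $K$ turns a Rankin product into the value at a CM point of a Hilbert modular form in two variables. As the weight tends $p$-adically to zero, that value is governed by the constant term of the form.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a CM field, $F$ its maximal real subfield and $\varepsilon$ the quadratic character of $K/F$. A finite order Hecke character $\chi$ of $F$ lifts to the character $\chi_K:=\chi\circ\N_{K/F}$ of $K$, and a comparison of Euler factors gives $L(s,\chi_K)=L(s,\chi\varepsilon)L(s,\chi)$. In 1980 Gross \cite{Gr} found the $p$-adic counterpart of this identity for $F=\Q$. For $\chi$ even and $p$ split in $K$ it has the shape
\begin{equation}\label{shape}
L_\Sigma(s,\chi_K)=(\text{elementary factor})\cdot L_p(s,\chi\varepsilon\omega)\,L_p(1-s,\chi^{-1}),
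\end{equation}
where $L_\Sigma$ is Katz's $p$-adic $L$-function on the cyclotomic line and $\omega$ is the Teichm\"uller character.

By work of Katz \cite{Ka}, Hida and Tilouine \cite{HT}, Cassou-Nogu\`es \cite{CN} and Deligne and Ribet \cite{DR}, both sides of \eqref{shape} are defined for any CM field with a $p$-ordinary CM type $\Sigma$, and one expects the formula to persist. There are several results in this direction. Colmez \cite{Co2} computed the leading term of Katz's function at the trivial character. B\"uy\"ukboduk and Sakamoto proved an algebraic analogue of \eqref{shape} for $\chi=1$, in which the three functions are replaced by invariants of Selmer complexes, defined up to units \cite[Thm.\ 5.24]{BS2}. They also described the trivial zeros of Katz's function assuming the Rubin--Stark conjecture and a reciprocity conjecture \cite{BS1}. Betina and Hsieh \cite{BH} obtained results on these zeros from congruences between Hilbert modular forms, assuming Leopoldt's conjecture for $F$ and a further conjecture of the same type. To our knowledge, \eqref{shape} itself was not known for any $K$ without an imaginary quadratic subfield.

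The trouble is that no character on the cyclotomic line lies in the range where Katz's function interpolates complex $L$-values. Gross overcame this at $s=0$, where Kronecker limit formulas express the complex and the $p$-adic values as logarithms of the same elliptic and circular units. For a general CM field one would need Rubin--Stark elements together with a $p$-adic limit formula for them, and both are conjectural.

Here we approach the cyclotomic line from inside the range of interpolation. Let $\psi_\kappa$ be an unramified Hecke character of $K$ of infinity type $\kappa\Sigma$, where $\kappa$ is large and $p$-adically close to $0$. If $g$ is an Eisenstein series of fixed weight $j+1$ and character $\chi\varepsilon$, its Rankin product with the theta series of $\psi_\kappa$ has a special value which is essentially
\begin{equation}\label{rankinintro}
L(0,\psi_\kappa^{-1})\cdot\frac{L(-j,\psi_\kappa^{-1}\chi_K)}{L(\kappa-j,\chi)}.
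\end{equation}
The first factor is a sum of values of Eisenstein series of weight $\kappa$ at CM points. If the $p$-adic zeta function of $F$ has a pole, the constant terms of these series grow $p$-adically while their other coefficients stay bounded. The $q$-expansion principle then gives the asymptotics of the first factor. We shall treat the whole product \eqref{rankinintro} in the same way. To do so we write $g=\sum_i\theta_ig_i$, where the $\theta_i$ are theta series of $K$ of weight one. This converts the Rankin product into a sum over $K\times K\cong\Mat_2(F)$, which is the value at a CM point of a Hilbert modular form in two variables. Its constant term again dominates, and exceeds the previous one by a factor tending to the constant term $2^{-[F:\Q]}L(-j,\chi\varepsilon)$ of $g$. Hence the quotient in \eqref{rankinintro}, divided by a period, tends to that number. This amounts to \eqref{shape} at $s=-j$.

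Several of the ingredients are familiar. That a pole of the $p$-adic zeta function makes Eisenstein series tend to a constant goes back to Serre \cite{Se}, and was exploited over totally real fields by Dasgupta, Darmon and Pollack \cite{DDP}. The resulting asymptotics of $L(0,\psi_\kappa^{-1})$ are essentially the special Kronecker limit formula of \cite{BH} (compare \cite{Co2}). Our two-variable forms are theta lifts to $\mathrm{O}(2,2)$, written as sums of kernels of Zagier's type \cite{Za}. Their evaluation at CM points is the seesaw behind Waldspurger's formula \cite{Wa}. The partial Fourier transform used to expand them, and the device of enlarging a quadratic space by dividing by a theta series, are standard in the theory of such lifts (see \cite{Bo}).

By Colmez's residue formula \cite{Co1}, the pole we need exists precisely when Leopoldt's conjecture holds for $F$ at $p$. We do not know how to dispense with it, so for an arbitrary CM field our proof of \eqref{shape} is conditional. It is unconditional for all CM extensions of real abelian fields, by Brumer's theorem \cite{Br}. We impose no condition on class numbers, on the ramification of $p$ in $F$, or on the order and conductor of $\chi$. The exact formula is Theorem \ref{Main}, at the end of the next section.

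The factorization carries results on Deligne--Ribet functions over to Katz's function. For example, it shows that $L_\Sigma(s,\chi_K)$ is not identically zero, and that its trivial zero at $s=0$ has at least the order conjectured in \cite[Conj.\ 1]{BH}, however large that order may be (Corollary \ref{Zeros}).

\section{The factorization formula}\label{Formula}

Throughout, $F$ is a totally real field of degree $n\ge2$, with ring of integers $\OO$, different $\fd$, discriminant $D$ and class number $h_F$, and $K$ is a totally imaginary quadratic extension of $F$. We write $\N$ for the absolute norm and $x\mapsto\bar x$ for complex conjugation on $K$.

We choose an odd prime $p$ and identify $\C$ with $\C_p$ by a field isomorphism. The symbol $|\ |$ denotes the $p$-adic absolute value and $|\ |_\infty$ the complex one. If $L$ is a lattice, $L_p:=L\otimes\Z_p$. For $x\in\Z_p^*$ we write $x=\omega(x)\langle x\rangle$ as usual, and we also denote by $\omega$ the Hecke character $\omega\circ\N$.

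We fix a $p$-ordinary CM type $\Sigma$ of $K$. Thus the set $\Sigma_p$ of primes above $p$ induced by $\Sigma$ is disjoint from its conjugate, and every prime of $F$ above $p$ splits in $K$. We identify $F\otimes\C$ with $\C^\Sigma$ and embed $K$ in it. For $x\in\C^\Sigma$ and $k\in\Z$ we set $x^{k\Sigma}:=\prod_\sigma x_\sigma^k$. If $x\in K^*$, then $x^\Sigma=\prod_{\fP\in\Sigma_p}\N_{K_\fP/\Q_p}(x)\in\Q_p^*$.

Lastly, we fix a totally even Hecke character $\chi$ of $F$ of finite order.\footnote{\ Totally odd characters give nothing new, since $(\chi\varepsilon)_K=\chi_K$.} Its conductor is $\ff=\ff_0\ff_1$, where $\ff_0$ is prime to $p$ and $\ff_1$ divides a power of $p$. All Hecke characters and complex $L$-functions are taken to be primitive.

\subsection{The weights $\kappa$ and the characters $\psi_\kappa$}\label{Weights}
The letter $\kappa$ will run through the factorials of large integers. \emph{Limits, bounds and the symbol $o(\ )$ refer to this sequence and to the $p$-adic absolute value}, unless we say otherwise. Note that $x^\kappa\to1$ whenever $|x|=1$.

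Let $h_K$ be the class number of $K$. For a fractional ideal $\fa$ of $K$ write $\fa^{h_K}=y\OO_K$ and put
$$
\psi_\kappa(\fa):=y^{(\kappa/h_K)\Sigma}.
$$
For large $\kappa$ this does not depend on $y$, because $u^{2\Sigma}=(u/\bar u)^\Sigma$ is a root of unity of bounded order for $u\in\OO_K^*$. Thus $\psi_\kappa$ is an unramified Hecke character, and for large $\kappa$
\begin{equation}\label{psi}
\psi_\kappa(x\OO_K)=x^{\kappa\Sigma},\qquad \psi_\kappa(\fa)\psi_\kappa(\bar\fa)=\N\fa^\kappa,\qquad\psi_\kappa(\fq\OO_K)=\N\fq^\kappa\quad(\fq\subset\OO).
\end{equation}
Moreover $\psi_\kappa(\fa)\to1$, uniformly for $\fa$ prime to the primes in $\Sigma_p$, as then $y^\Sigma\in\Z_p^*$.

\subsection{The Deligne--Ribet functions}\label{DRsection}
Let $\eta$ be a totally even character of $F$ of finite order and conductor $\fc$. Put $\e(x):=\exp(2\pi i\,\mathrm{Tr}\,x)$ for $x\in F\otimes\C$, and
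$$
C_k:=\Big(\frac{(-2\pi i)^k}{(k-1)!}\Big)^{n},\qquad\qquad \fg(\eta):=\sum_{x\in\fc^{-1}\fd^{-1}/\fd^{-1}}\eta(x\fc\fd)\,\e(x),
$$
the representatives $x$ being nonzero. For even $k\ge2$ the functional equation reads
\begin{equation}\label{FE}
C_k^{-1}L(k,\eta)=2^{-n}\fg(\eta)\sqrt D\,(D\,\N\fc)^{-k}\,L(1-k,\eta^{-1}).
\end{equation}
By \cite{CN} and \cite{DR} there is an analytic function $L_p(s,\eta)$ of $s\in\Z_p$, except for at most a simple pole at $s=1$ when $\eta=1$, such that
\begin{equation}\label{DRint}
L_p(1-k,\eta)=L(1-k,\eta\omega^{-k})\prod_{\fp\mid p}\big(1-\eta\omega^{-k}(\fp)\N\fp^{k-1}\big)\qquad(k\ge1).
\end{equation}
By \eqref{FE} it is not identically zero, so it has only finitely many zeros. If $j\ge0$ is a multiple of $p-1$ and $(j,\eta)\ne(0,1)$, then \eqref{DRint} gives
\begin{equation}\label{DRlim}
L(1+j-\kappa,\eta)\ \longrightarrow\ L_p(1+j,\eta).
\end{equation}
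Colmez \cite{Co1} proved that the residue of $L_p(s,1)$ at $s=1$ is a nonzero multiple of the $p$-adic regulator of $F$. Leopoldt's conjecture, which asserts that this regulator is not zero, therefore implies
\begin{equation}\label{pole}
|Z_\kappa|\to\infty,\qquad\text{where}\quad Z_\kappa:=2^{-n}h_F^{-1}\sqrt D\,\zeta_F(1-\kappa).
\end{equation}
We use the conjecture only through \eqref{pole}.

\subsection{The Katz function}\label{Katzsection}
Choose $\vartheta\in K$ with $\bar\vartheta=-\vartheta$, with $\mathrm{Im}\,\sigma(\vartheta)>0$ for $\sigma\in\Sigma$, and with $2\vartheta\OO_{K,p}=\fd\OO_{K,p}$. Let $\Omega,\Omega_p\in(\C^*)^\Sigma$ be Katz's complex and $p$-adic periods \cite[\S5.1]{Ka}. Thus $\Omega\OO_K$ is the period lattice of the abelian variety $\C^\Sigma/\OO_K$ with respect to a $p$-integral basis of differentials, and the coordinates of $\Omega_p$ are $p$-adic units.

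Let $\mathfrak{C}$ be the prime-to-$p$ part of the conductor of $\chi_K$. Katz \cite[Thm.\ 5.3.0]{Ka} and Hida and Tilouine \cite[Thm.\ II]{HT} constructed a bounded measure $\mu_\Sigma$ on the ray class group of $K$ modulo $\mathfrak{C}p^\infty$. An algebraic Hecke character defines a continuous character of this group having the same values on ideals prime to $p\mathfrak{C}$. We need the interpolation formula only for
\begin{equation}\label{lambda}
\lambda=\lambda_{\kappa,j}:=\psi_\kappa^{-1}\chi_K\N^j\qquad\qquad(0\le 2j<\kappa),
\end{equation}
where it reads
\begin{equation}\label{Katzint}
\frac{1}{\Omega_p^{\kappa\Sigma}}\int\lambda\,d\mu_\Sigma=[\OO_K^*:\OO^*]\,W_p(\lambda)\,E_p(\lambda)\,\frac{\pi^{nj}\,\Gamma(\kappa-j)^n}{\sqrt D\,(\mathrm{Im}\,\vartheta)^{j\Sigma}\,\Omega^{\kappa\Sigma}}\,L(0,\lambda).
\end{equation}
Here
$$
E_p(\lambda):=\prod_{\fP\in\Sigma_p,\ \fP\nmid\ff_1}\big(1-\lambda(\bar\fP)\big)\big(1-\lambda(\fP)^{-1}\N\fP^{-1}\big),
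$$
and $W_p(\lambda)$ is the local constant at $\Sigma_p$ of \cite{HT}. Write $\ff_1\OO_K=\fF\bar\fF$ with $\fF$ supported on $\Sigma_p$. As $\lambda$ is an unramified twist of $\chi_K$,
\begin{equation}\label{Wp}
W_p(\lambda)=W_p(\chi_K)\,\psi_\kappa(\fF)\,\N\fF^{-j}.
\end{equation}
The number $W_p(\chi_K)$ is a nonzero Gauss sum modulo $\fF$ divided by $\N\fF$. It equals $1$ if $\chi$ is unramified above $p$. The cyclotomic Katz function is the analytic function
$$
L_\Sigma(s,\chi_K):=\int\chi_K\langle\N\rangle^{-s}\,d\mu_\Sigma\qquad\qquad(s\in\Z_p).
$$

\subsection{The elementary factor}
Put
\begin{equation}\label{constants}
c_\chi:=4^{-n}[\OO_K^*:\OO^*]\,W_p(\chi_K)\,\fg(\chi),\qquad\qquad u_\chi:=\frac{D\,\N\ff_0}{(2\vartheta)^\Sigma}.
\end{equation}
Then $c_\chi$ is a nonzero algebraic number, and $u_\chi\in\Z_p^*$ by the choice of $\vartheta$.\footnote{\ Other normalizations of Katz's measure differ from \eqref{Katzint} by a constant and a translation in the ray class group. This affects only the two numbers in \eqref{constants}.} With this notation the factorization is as follows.

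\begin{theo}\label{Main}
Let $K$ be a CM field with maximal real subfield $F\ne\Q$, let $p$ be an odd prime and let $\Sigma$ be a $p$-ordinary CM type of $K$. Assume Leopoldt's conjecture for $F$ at $p$. Then for every totally even Hecke character $\chi$ of $F$ of finite order we have the identity of meromorphic functions on $\Z_p$
\begin{equation}\label{factorization}
L_\Sigma(s,\chi_K)=c_\chi\,\langle u_\chi\rangle^{-s}\,L_p(s,\chi\varepsilon\omega)\,L_p(1-s,\chi^{-1}).
\end{equation}
In particular, \eqref{factorization} holds unconditionally if $F/\Q$ is abelian, and hence for every quartic CM field.
\end{theo}

The last assertion follows from the first, as Brumer \cite{Br} proved Leopoldt's conjecture for abelian fields.

\begin{coro}\label{Zeros}
Under the hypotheses of Theorem \ref{Main}, $L_\Sigma(s,\chi_K)$ is not identically zero. If $r$ is the number of primes $\fp\mid p$ of $F$ with $\chi(\fp)=1$, its order of vanishing at $s=0$ is at least $r$ when $\chi\ne1$, and at least $r-1$ when $\chi=1$.
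\end{coro}
\begin{proof}
Neither $L$-function on the right of \eqref{factorization} is identically zero. Since $\varepsilon(\fp)=1$ for $\fp\mid p$, the first one vanishes to order at least $r$ at $s=0$, by the theorem of Charollois--Dasgupta \cite{CD} and Spiess \cite{Sp}. The second one has at most a simple pole there, and has none unless $\chi=1$.
\end{proof}

The proof of Theorem \ref{Main} occupies the rest of the paper, and from now on we assume \eqref{pole}. In \S\ref{Forms} we construct Hilbert modular forms in two variables and show that their constant terms dominate. The field $K$ plays no role there. In \S\ref{CM} we evaluate these forms at a CM point and recognize the result as a product of $L$-values.

\section{Hilbert modular forms with a dominant constant term}\label{Forms}

\subsection{Preliminaries on modular forms and test functions}\label{Prelim}
Let $\HH\subset F\otimes\C$ be the product of $n$ upper half-planes, and extend $\N$ from $F$ to $F\otimes\C$ as the product of the coordinates. If $h\in\Mat_2(F)$ has bottom row $(c,d)$ and totally positive determinant, put $(f|_kh)(\tau):=\N(c\tau+d)^{-k}f(h\tau)$. Let
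$$
R:=\begin{pmatrix}\OO&\fd^{-1}\\ \fd&\OO\end{pmatrix},
$$
and call $\gamma\in\SL_2(F)$ \emph{$p$-integral} if $\gamma\in R_p$. The $p$-integral matrices act transitively on $\mathbb{P}^1(F)$, because the localization of $\OO$ at $p$ is a principal ideal domain. For a positive integer $M$ prime to $p$ let
$$
\Gamma(M):=\SL_2(F)\cap(1+MR),\qquad\Gamma(M;\ff_1):=\big\{\mt{*}{*}{c}{d}\in\Gamma(M)\,\big|\ c\in\ff_1\fd\big\}.
$$
We write $\MM_k(\Gamma)$ for the space of holomorphic functions on $\HH$ invariant in weight $k$ under a congruence subgroup $\Gamma$. If $\xi$ is a character of $(\OO/\ff_1)^*$, then $\MM_k(M,\xi)$ consists of the forms with $f|_k\gamma=\xi(d)f$ for $\gamma\in\Gamma(M;\ff_1)$.

We recall some standard facts. As $n\ge2$, every $f\in\MM_k(\Gamma)$ has an expansion $\sum_ma_f(m)\e(m\tau)$, where $a_f(m)=0$ unless $m=0$ or $m\gg0$. For $m\gg0$, $|a_f(m)|_\infty$ is at most a constant times a power of $\N(m)$. The space $\MM_k(\Gamma)$ has finite dimension and is spanned by forms whose coefficients are algebraic integers. Hence
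$$
\|f\|:=\sup_m|a_f(m)|
$$
is finite. We use the same notation for any Fourier series in one or two variables. Clearly $\|fg\|\le\|f\|\,\|g\|$ for modular forms $f$ and $g$.

Let $\A$ be the ring of finite adeles of $F$. A \emph{test function} on an $F$-vector space $V$ of finite dimension is a locally constant function of compact support on $V\otimes_F\A$. It takes finitely many values, and we identify it with its restriction to $V$. The character $\e$ of $F$ extends continuously to $\A$. We use the self-dual Haar measure on $\A$, for which the closure of a fractional ideal $\fa$ has volume $\vol(\fa)=(\N\fa\sqrt D)^{-1}$. For a test function $\varphi$ on $F$, Poisson summation gives the Lipschitz formula
\begin{equation}\label{Lipschitz}
\sum_{t\in F}\frac{\varphi(t)}{\N(\tau+t)^{k}}=C_k\sum_{r\gg0}\N(r)^{k-1}\e(r\tau)\int_\A\varphi(t)\e(rt)\,dt\qquad(\tau\in\HH,\ k\ge2).
\end{equation}
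If a function on $V-\{0\}$ is invariant under a subgroup $U\subset\OO^*$ of finite index, then $\sum^*$ denotes its sum over $(V-\{0\})/U$, divided by $[\OO^*:U]$. This does not depend on $U$.

\begin{defi}
A test function on $F^2$, on $\Mat_2(F)$ or on $K$ is \emph{standard} if it is the product of a function of the coordinates away from $p$ with the characteristic function of $\OO_p\oplus\fd_p^{-1}$, of $R_p$ or of $\OO_{K,p}$, respectively.
\end{defi}

Write $\binom{y}{w}$ for the matrix with rows $y$ and $w$. The partial Fourier transform of a test function $\Psi$ on $\Mat_2(F)$ is
\begin{equation}\label{partial}
\widehat\Psi\binom{y'}{w}:=\int_{\A^2}\Psi\binom{y}{w}\,\e\Big(\!\det\binom{y'}{y}\Big)\,dy.
\end{equation}
The lattice $\OO_p\oplus\fd_p^{-1}$ is its own dual under this pairing, so $\widehat\Psi$ is standard whenever $\Psi$ is.

\subsection{The forms $\Phi_\kappa$}
Let $\Psi$ be a standard test function on $\Mat_2(F)$. We say that an integer $M\ge3$ prime to $p$ is \emph{adapted} to $\Psi$ if
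$$
\Psi(\gamma v)=\Psi(v\gamma)=\Psi(v),\qquad\widehat\Psi(\gamma v)=\widehat\Psi(v)\qquad\qquad\big(\gamma\in\Gamma(M)\big).
$$
Every sufficiently divisible $M$ prime to $p$ is adapted, as $\Psi$ and $\widehat\Psi$ are standard. We say that a positive multiple $j$ of $p-1$ is \emph{regular} for $M$ if $L_p(1+j,\eta)\ne0$ for every totally even character $\eta$ of conductor dividing $M\ff_1$. By \S\ref{DRsection}, this excludes only finitely many $j$.

For $v\in\Mat_2(F)$ and $\tau_1,\tau_2\in\HH$ put
$$
\ell_v(\tau_1,\tau_2):=(1,\tau_2)\,v\binom{\tau_1}{1}=v_{11}\tau_1+v_{12}+\tau_2(v_{21}\tau_1+v_{22}).
$$
The aim of this section is the following estimate.

\begin{prop}\label{Dominant}
Let $\Psi$ be standard, let $M$ be adapted to $\Psi$, let $j$ be regular for $M$, let $\xi$ be a primitive character of $(\OO/\ff_1)^*$ and let $f\in\MM_j(M,\xi)$. For large $\kappa$ the series
\begin{equation}\label{Phi}
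\Phi_\kappa(\tau_1,\tau_2)=\Phi_\kappa(\tau_1,\tau_2;f,\Psi):=\ssum_{v\in\Mat_2(F)}\frac{\Psi(v)\,a_f(\det v)}{\N\big(\ell_v(\tau_1,\tau_2)\big)^{\kappa}}
\end{equation}
converges absolutely and defines an element of $\MM_\kappa(\Gamma(M))\otimes\MM_\kappa(\Gamma(M))$. Moreover,
\begin{equation}\label{dominant}
\big\|C_\kappa^{-1}\Phi_\kappa-a_f(0)\Psi(0)Z_\kappa\big\|=o(|Z_\kappa|).
\end{equation}
\end{prop}

\noindent We prove this in \S\ref{ProofDominant}, after bounding the Eisenstein series and Hecke sums which make up the Fourier expansion of $\Phi_\kappa$.

\subsection{Eisenstein series}
For a test function $\phi$ on $F^2$ and an even integer $k\ge4$, let
$$
G_k(\tau;\phi):=\ssum_{(c,d)\in F^2}\phi(c,d)\,\N(c\tau+d)^{-k}.
$$
For $\gamma\in\SL_2(F)$ we have $G_k(\,\cdot\,;\phi)|_k\gamma=G_k(\,\cdot\,;\phi^\gamma)$, where $\phi^\gamma(w):=\phi(w\gamma^{-1})$. In particular, if $\phi$ is standard, then $G_k(\,\cdot\,;\phi)\in\MM_k(\Gamma(M))$ for some $M$ prime to $p$.

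\begin{lemm}\label{Nonconstant}
Suppose that $\phi$ is invariant under translation of its second variable by $\fa_p$, for some fractional ideal $\fa$. Then there is a constant $B$, independent of $k$, such that the nonconstant Fourier coefficients of $C_k^{-1}G_k(\,\cdot\,;\phi)$ have absolute value at most $B\,|\N(\fa\fd)|^{-k}$.
\end{lemm}
\begin{proof}
Put $\phi'(c,r):=\int_\A\phi(c,d)\e(rd)\,dd$. For $c\ne0$ substitute $d=ct$ and apply \eqref{Lipschitz}. The coefficient of $\e(m\tau)$ in $C_k^{-1}G_k$, for $m\gg0$, is then the finite sum
$$
\ssum_{c\in F}\mathrm{sign}(\N c)\,\phi'(c,m/c)\,\N(m/c)^{k-1}.
$$
The test function $\phi'$ takes finitely many values, and $\phi'(c,r)=0$ unless $r\in(\fa\fd)^{-1}_p$.
\end{proof}

\begin{lemm}\label{Eisenstein}
If $\phi$ is standard, then $\big\|C_\kappa^{-1}G_\kappa(\,\cdot\,;\phi)-\phi(0)Z_\kappa\big\|=o(|Z_\kappa|)$.
\end{lemm}
\begin{proof}
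By Lemma \ref{Nonconstant} with $\fa=\fd^{-1}$, the nonconstant coefficients are bounded. They are therefore $o(|Z_\kappa|)$ by \eqref{pole}. The constant term is
$$
A_\kappa(\varphi):=C_\kappa^{-1}\ssum_{d\in F}\varphi(d)\N(d)^{-\kappa},\qquad\text{where }\varphi(d):=\phi(0,d),
$$
and we must show that $A_\kappa(\varphi)/Z_\kappa\to\varphi(0)$.

At a prime $\fq$, the locally constant functions of compact support on $F_\fq$ are spanned by the dilates of the characteristic function of $\OO_\fq$ and the dilates of the nontrivial characters of $\OO_\fq^*$, extended by zero. By linearity we may therefore assume that $\varphi(d)=\nu(d/t)$. Here $\nu$ is a primitive character modulo an ideal $\fc$ prime to $p$, viewed as a function on $\A$ supported on $\widehat\OO$, and $t\in\A^*$ generates an ideal $\fa$ with $\fa\fd$ prime to $p$. Note that $\varphi(0)=1$ if $\fc=\OO$, and that $\varphi(0)=0$ otherwise.

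If $\nu$ is nontrivial on $\OO^*$, then $A_\kappa(\varphi)=0=\varphi(0)$. If it is trivial there, exactly $h_F$ characters $\eta$ of $\A^*/F^*$ restrict to $\nu^{-1}$ on $\widehat\OO^*$. They are totally even of conductor $\fc$, and $\nu(d/t)=\eta(t)\eta(d\fa^{-1})$ for nonzero $d\in\fa$. By orthogonality and \eqref{FE},
$$
A_\kappa(\varphi)=\frac{\N\fa^{-\kappa}}{h_FC_\kappa}\sum_\eta\eta(t)L(\kappa,\eta)=\frac{\sqrt D\,\N(\fa\fd\fc)^{-\kappa}}{2^nh_F}\sum_\eta\eta(t)\fg(\eta)L(1-\kappa,\eta^{-1}).
$$
Now $\N(\fa\fd\fc)^{-\kappa}\to1$, and the terms with $\eta\ne1$ are bounded by \eqref{DRlim}. The trivial character occurs if and only if $\fc=\OO$, and it then contributes $(1+o(1))Z_\kappa$.
\end{proof}

Next we bound the Eisenstein series belonging to the cusp at infinity. The bottom rows of the matrices in $\Gamma(M;\ff_1)$ form the set
$$
W:=\big\{(c,d)\ \big|\ c\in M\ff_1\fd,\ \ d\in1+M\OO,\ \ c\fd^{-1}+d\OO=\OO\big\}.
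$$
For $b\ge4$ even, put
\begin{equation}\label{Eb}
E_b(\tau):=\ssum_{(c,d)\in W}\xi(d)\,\N(c\tau+d)^{-b}.
\end{equation}

\begin{lemm}\label{Bounded}
Let $\xi$ be primitive modulo $\ff_1$, let $j$ be regular for $M$, and put $b:=\kappa-j$. Then $\|E_b|_b\gamma\|$ is bounded for each $p$-integral $\gamma$.
\end{lemm}
\begin{proof}
The constant term of $E_b|_b\gamma$ comes from the $w\in W$ for which $w\gamma$ has the form $(0,d')$. Any two such $w$ differ by a unit. Each of them is a primitive vector of $\fd_p\oplus\OO_p$, a lattice preserved by $\gamma$, so $\N(d')$ is a $p$-adic unit. Thus the constant term is bounded.

For a fractional ideal $\ft$ prime to $M\ff_1$, define a test function $\phi_\ft$ on $F^2$ as follows. It vanishes unless $c\in M\ff_1\fd\ft$, $d\in\ft$, and $d$ is a unit congruent to $1$ modulo $M$ at the primes dividing $M\ff_1$. In that case $\phi_\ft(c,d):=\xi(d)$. Put $H(\ft):=\N\ft^b\,G_b(\,\cdot\,;\phi_\ft)$. M\"obius inversion gives
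$$
E_b=\sum_{\ft}\mu(\ft)\,\N\ft^{-b}H(\ft),
$$
where $\ft$ runs over the integral ideals prime to $M\ff_1$. Suppose $\alpha\in F^*$ is prime to $M\ff_1$ and congruent to $1$ modulo $M$. Then $\phi_{\alpha\ft}(\alpha w)=\xi(\alpha)\phi_\ft(w)$, so $H(\alpha\ft)=\xi(\alpha)H(\ft)$ since $b$ is even. Hence $H$ is a function on the ray class group $\mathrm{Cl}$ modulo $M\ff_1$, with no condition at infinity, and
$$
H(\ft)=\sum_\eta\eta(\ft)H_\eta,\qquad\qquad H_\eta:=\frac1{\#\mathrm{Cl}}\sum_{\ft\in\mathrm{Cl}}\eta^{-1}(\ft)H(\ft).
$$
Here $\eta$ runs over the characters of $\mathrm{Cl}$ with $\eta(\alpha\OO)=\xi(\alpha)$ for all such $\alpha$. As $\xi$ is primitive, the conductor of $\eta$ is $\fc_\eta\ff_1$ with $\fc_\eta\mid M$. It follows that
\begin{equation}\label{Ebsum}
E_b=\sum_\eta\frac{H_\eta}{L^M(b,\eta)},\qquad\qquad L^M(b,\eta):=L(b,\eta)\prod_{\fq\mid M}\big(1-\eta(\fq)\N\fq^{-b}\big).
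\end{equation}

Put $Q_b:=C_b^{-1}(D\,\N\ff_1)^b$. By \eqref{FE} and \eqref{DRlim},
$$
Q_b\,L^M(b,\eta)\ \longrightarrow\ 2^{-n}\fg(\eta)\sqrt D\,\N\fc_\eta^{\,j}\,L_p(1+j,\eta^{-1})\prod_{\fq\mid M}\big(1-\eta(\fq)\N\fq^{j}\big).
$$
This limit is not zero, because $j$ is regular and positive. In the definition of $H_\eta$ we may take the representatives $\ft$ prime to $p$. Then $\phi_\ft$ is invariant under translation by $\ff_1(\fd_p\oplus\OO_p)$, and hence so is $\phi_\ft^\gamma$. By Lemma \ref{Nonconstant} with $\fa=\ff_1$, the nonconstant coefficients of $Q_bH_\eta|_b\gamma$ are bounded. The lemma now follows from \eqref{Ebsum}.
\end{proof}

\subsection{Hecke sums}
For $r\gg0$ let $X_r$ be the set of matrices in $\Mat_2(F)$ of determinant $r$. The next lemma is a version of the integrality of Hecke operators.

\begin{lemm}\label{Hecke}
Let $\Gamma\subset\SL_2(F)$ be a congruence subgroup, and let $\Xi$ be a standard test function on $\Mat_2(F)$ invariant under left multiplication by $\Gamma$. There are finitely many $p$-integral matrices $\gamma_i$ and a constant $B$ with the following property. For all $k\ge1$, $P\in\MM_k(\Gamma)$ and $r\gg0$, the sum
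$$
T_rP:=\N(r)^{k-1}\sum_{h\in\Gamma\backslash X_r}\Xi(h)\,P|_kh
$$
has finitely many nonzero terms, and $\|T_rP\|\le B\max_i\|P|_k\gamma_i\|$.
\end{lemm}
\begin{proof}
Choose $p$-integral $\gamma_i$ such that the $\gamma_i\infty$ represent the cusps of $\Gamma$. Then $X_r$ is the disjoint union of the sets $\Gamma\gamma_iY_r$, where $Y_r$ consists of the upper triangular matrices in $X_r$. The group $\gamma_i^{-1}\Gamma\gamma_i\cap Y_1$ acts freely on $Y_r$. It contains, with some finite index $e_i$, a group
$$
\Delta_i=\big\{\mt{u^{-1}}{s}{0}{u}\ \big|\ u\in U_i,\ s\in\fn_i\big\},
$$
where $U_i\subset\OO^*$ has finite index and $\fn_i$ is a fractional ideal. Representatives for $\Delta_i\backslash Y_r$ are the matrices $\mt{\alpha}{\beta}{0}{\delta}$ with $\delta\in F^*/U_i$, $\alpha=r/\delta$ and $\beta\in F/\delta\fn_i$. Writing $P_i:=P|_k\gamma_i$, we get
$$
T_rP(\tau)=\sum_i\frac1{e_i}\sum_{\delta}\sum_\beta\frac{\N(\alpha)^{k-1}}{\N(\delta)}\ \Xi\big(\gamma_i\mt{\alpha}{\beta}{0}{\delta}\big)\,P_i\Big(\frac{\alpha\tau+\beta}{\delta}\Big).
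$$
In a nonzero term $\alpha$, $\beta$ and $\delta$ lie in a fixed fractional ideal. Since $\alpha\delta=r$, there are finitely many such terms.

Now expand $P_i$ in its Fourier series. The sum of a periodic test function over $F/\delta\fn_i$ is $|\N\delta|_\infty/\vol(\fn_i)$ times its integral over $\A$. Therefore
$$
T_rP(\tau)=\sum_i\frac1{e_i\vol(\fn_i)}\sum_\delta\sum_m\mathrm{sign}(\N\delta)\,\N(\alpha)^{k-1}\,\Xi_i\Big(\alpha,\delta,\frac m\delta\Big)\,a_{P_i}(m)\,\e\Big(\frac{m\alpha\tau}\delta\Big),
$$
where
$$
\Xi_i(\alpha,\delta,y):=\int_\A\Xi\big(\gamma_i\mt{\alpha}{\beta}{0}{\delta}\big)\e(y\beta)\,d\beta .
$$
The $\Xi_i$ are test functions on $F^3$ which do not depend on $r$, $k$ or $P$. They vanish unless $\alpha\in\OO_p$, because $\Xi$ is standard and $\gamma_i\in R_p^*$. Thus $|\N(\alpha)^{k-1}|\le1$ in every nonzero term, and the bound follows.
\end{proof}

\subsection{Proof of Proposition \ref{Dominant}}\label{ProofDominant}
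We begin with convergence. Let $\tau_1,\tau_2$ lie in the upper half-plane, and let $v\ne0$ be a real matrix with $\det v\ge0$. If the bottom row of $v$ is zero, then $\ell_v=v_{11}\tau_1+v_{12}\ne0$. Otherwise $\ell_v=(v_{21}\tau_1+v_{22})(v\tau_1+\tau_2)\ne0$, since $\mathrm{Im}(v\tau_1)\ge0$. By homogeneity $|\ell_v|_\infty$ is at least a constant times the Euclidean length of $v$, locally uniformly in $\tau_1,\tau_2$. For $v\in\Mat_2(F)$ let $J(v)$ be the product of the lengths of its $n$ real conjugates. The series \eqref{Phi} is then majorized by a constant times $\sum^*J(v)^{A-\kappa}$, where $A$ is fixed and $v$ runs over a lattice. This converges for $\kappa>A+4$.

Applying $|_\kappa\gamma$ in the variable $\tau_1$ replaces $\ell_v$ by $\ell_{v\gamma}$. Applying it in $\tau_2$ replaces $\ell_v$ by $\ell_{\gamma'v}$, where $\gamma'$ is $\gamma$ with its diagonal entries exchanged. Neither change affects $\det v$. As $M$ is adapted to $\Psi$, the function $\Phi_\kappa$ is modular for $\Gamma(M)$ in each variable, and so lies in the tensor product.

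Write $\Phi_\kappa=\sum_r\Phi_{\kappa,r}(\tau_1)\e(r\tau_2)$. The matrices with bottom row zero contribute
\begin{equation}\label{rzero}
a_f(0)\,G_\kappa(\tau_1;\phi),\qquad\text{where }\phi(y):=\Psi\binom y0.
\end{equation}
For each $w=(c,d)\ne0$ choose $\gamma_w\in\SL_2(F)$ with bottom row $w$. The matrices with this bottom row are $v=\mt mt01\gamma_w$ with $m,t\in F$, and
$$
\det v=m,\qquad\qquad\ell_v(\tau_1,\tau_2)=(c\tau_1+d)\big(m\,\gamma_w\tau_1+\tau_2+t\big).
$$
We apply \eqref{Lipschitz} to the sum over $t$. It shows that these matrices do not contribute to $\Phi_{\kappa,0}$, which thus equals \eqref{rzero}. For $r\gg0$ it gives
\begin{equation}\label{rpositive}
\Phi_{\kappa,r}(\tau_1)=C_\kappa\N(r)^{\kappa-1}\ssum_{w}\N(c\tau_1+d)^{-\kappa}\sum_ma_f(m)\,\e(mr\,\gamma_w\tau_1)\,I_w(m,r),
\end{equation}
where $I_w(m,r):=\int_\A\Psi\big(\mt mt01\gamma_w\big)\e(rt)\,dt$.

Take $y=(m,t)\gamma_w$ and $y'=(r,s)\gamma_w$ in \eqref{partial}, so that $\det\binom{y'}y=rt-sm$. Fourier inversion in $s$ yields
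$$
I_w(m,r)=\int_\A\widehat\Psi\big(\mt rs01\gamma_w\big)\e(sm)\,ds.
$$
Put $\fn:=M\fd^{-1}$. If $a_f(m)\ne0$, the integrand is invariant under $s\mapsto s+\fn$. Hence the sum over $m$ in \eqref{rpositive} equals the finite sum
$$
\vol(\fn)\sum_{s\in F/\fn}\widehat\Psi\big(\mt rs01\gamma_w\big)\,f(r\,\gamma_w\tau_1+s).
$$
The matrices $\mt rs01\gamma_w$ are exactly the elements of $X_r$ with bottom row $w$. Let $U$ be the group of units congruent to $1$ modulo $M\ff_1$, put $\Gamma:=\Gamma(M;\ff_1)$, and let $\Delta\subset\Gamma$ be the group of matrices $\mt{u^{-1}}{s}{0}{u}$ with $u\in U$ and $s\in\fn$. Then \eqref{rpositive} becomes
$$
\Phi_{\kappa,r}=\frac{C_\kappa\vol(\fn)}{[\OO^*:U]}\,\N(r)^{\kappa-1}\sum_{h\in\Delta\backslash X_r}\widehat\Psi(h)\,f|_\kappa h.
$$
Taking bottom rows identifies $\Delta\backslash\Gamma$ with $W/U$. Since $f$ has weight $j$ and character $\xi$, we find, with $b:=\kappa-j$ and $E_b$ as in \eqref{Eb},
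$$
\sum_{\gamma\in\Delta\backslash\Gamma}f|_\kappa\gamma=[\OO^*:U]\,fE_b\in\MM_\kappa(\Gamma).
$$
This series converges absolutely, and only finitely many $\Gamma$-orbits in $X_r$ meet the support of $\widehat\Psi$. We may therefore group the $h$ by orbits. In the notation of Lemma \ref{Hecke}, with $\Xi=\widehat\Psi$, the result is
$$
C_\kappa^{-1}\Phi_{\kappa,r}=\vol(\fn)\,T_r(fE_b)\qquad\qquad(r\gg0).
$$
The finitely many forms $f|_j\gamma_i$ do not depend on $\kappa$, and $\|E_b|_b\gamma_i\|$ is bounded by Lemma \ref{Bounded}. By Lemma \ref{Hecke}, $\|C_\kappa^{-1}\Phi_{\kappa,r}\|$ is bounded independently of $\kappa$ and of $r\gg0$. Finally, the function $\phi$ in \eqref{rzero} is standard and $\phi(0)=\Psi(0)$. Lemma \ref{Eisenstein} and \eqref{pole} now give \eqref{dominant}.\qed

\section{CM points and the factorization}\label{CM}

\subsection{The point $z$}
Let $\vartheta$ be as in \S\ref{Katzsection} and put
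\begin{equation}\label{rho}
z:=-\frac1{2\vartheta}\in K\cap\HH,\qquad\qquad\rho:=(2\pi i\,z/\Omega)^\Sigma.
\end{equation}
Then $\bar z=-z$, and $z$ generates $\fd^{-1}\OO_{K,p}$. Since $p$ is odd, splitting an element of $K$ into its real and purely imaginary parts shows that
\begin{equation}\label{lattice}
\fd_pz+\OO_p=\OO_{K,p},\qquad\qquad\OO_pz+\fd_p^{-1}=z\OO_{K,p}.
\end{equation}
The $q$-expansion principle takes the following form at $z$.

\begin{lemm}\label{qexp}
Let $M\ge3$ be prime to $p$ and let $c\in\C$. For $f\in\MM_\kappa(\Gamma(M))$ and $\Phi\in\MM_\kappa(\Gamma(M))\otimes\MM_\kappa(\Gamma(M))$ we have
$$
\big|(\Omega_p^\Sigma\rho)^\kappa f(z)-c\big|\le\|f-c\|,\qquad\big|(\Omega_p^\Sigma\rho)^{2\kappa}\Phi(z,z)-c\big|\le\|\Phi-c\|.
$$
\end{lemm}
\begin{proof}
We use the theory of $p$-adic Hilbert modular forms, as in \cite[\S\S1.9, 1.10, 5.1]{Ka}, \cite[\S\S4, 5]{DR} and \cite[\S1]{HT}.\footnote{\ These references use level structures of type $\Gamma_{00}$. To reduce to that case replace $f(\tau)$ by $f(M\tau)$, which has level $\Gamma_{00}(M^2)$, and $z$ by $z/M$. Nothing changes at $p$.} It provides two facts. First, classical forms of all weights, including the constants, define $p$-adic modular forms with the same $q$-expansions. Second, a $p$-adic modular form whose $q$-expansion is integral is itself integral, and so takes integral values on ordinary abelian schemes with trivialized formal group.

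In the algebraic theory $f(\tau)$ is the value of $f$ on the abelian variety and differentials having period lattice $2\pi i(\OO\tau+\fd^{-1})$, and the Fourier expansion of $f$ is its $q$-expansion. By \eqref{lattice}, the lattice $L:=z^{-1}(\OO z+\fd^{-1})\subset K$ agrees with $\OO_K$ at $p$. The abelian variety belonging to $z$ is therefore related to $\C^\Sigma/\OO_K$ by an isogeny of degree prime to $p$. Hence it has good ordinary reduction, and $\Omega L$ is the period lattice of a $p$-integral basis of its differentials. By homogeneity the value of $f$ on $\Omega L$ is $\rho^\kappa f(z)$. By the definition of $\Omega_p$, its value there as a $p$-adic modular form is $(\Omega_p^\Sigma\rho)^\kappa f(z)$. The first inequality follows on applying the second fact above to scalar multiples of $f-c$.

Now write $\Phi=\sum_r\Phi_r(\tau_1)\e(r\tau_2)$ and put $f:=(\Omega_p^\Sigma\rho)^\kappa\Phi(z,\,\cdot\,)$. Applying the first inequality to each $\Phi_r$, with the constant $c$ for $r=0$ and $0$ otherwise, gives $\|f-c\|\le\|\Phi-c\|$. Applying it to $f$ then gives the second inequality.
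\end{proof}

To $(x,y)\in K\times K$ we attach the $F$-linear endomorphism $t\mapsto xt+y\bar t$ of $K$. Let $v=v(x,y)$ be its matrix in the basis $z,1$, so that
$$
v_{11}z+v_{12}=(x-y)z,\qquad\qquad v_{21}z+v_{22}=x+y.
$$
The map $(x,y)\mapsto v(x,y)$ is an $F$-linear isomorphism from $K\times K$ onto $\Mat_2(F)$, and
\begin{equation}\label{seesaw}
\det v=x\bar x-y\bar y,\qquad\qquad\ell_v(z,z)=2zx.
\end{equation}
By \eqref{lattice}, $v\in R_p$ if and only if $x-y$ and $x+y$ lie in $\OO_{K,p}$. Thus $\OO_{K,p}\times\OO_{K,p}$ corresponds to $R_p$.

\subsection{Division by theta series}
Let $\Theta$ be the space of the series $\sum_{y\in K}\varphi(y)\e(y\bar y\tau)$, where $\varphi$ is a standard test function on $K$.

\begin{lemm}\label{Division}
There are an integer $M_1$ prime to $p$ and finitely many $\theta_i\in\Theta\cap\MM_1(\Gamma(M_1))$ such that, for every congruence subgroup $\Gamma\subset\Gamma(M_1)$,
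$$
\MM_{j+1}(\Gamma)=\sum_i\theta_i\,\MM_j(\Gamma)\qquad\text{for all sufficiently large }j.
$$
\end{lemm}
\begin{proof}
The elements of $\Theta$ are modular forms of weight one, on which $\SL_2(F)$ acts through the Weil representation on $\varphi$ \cite{We}. As $K/F$ is unramified above $p$, the norm form is unimodular on $\OO_{K,p}$. The characteristic function of this lattice is therefore fixed by the upper and lower unipotent matrices in $R_p$, and these generate the group of matrices of determinant $1$ in $R_p$. Hence $\Theta$ is stable under $p$-integral matrices, and each of its elements is invariant under $\Gamma(M)$ for some $M$ prime to $p$.

Let $\theta\in\Theta$ be the series of the lattice $\OO_K$. For integers $m$ prime to $p$, the series $\theta(m^2\tau)$ of $m\OO_K$ lies in $\Theta$. For fixed $\tau\in\HH$ it tends to $1$ in the complex topology as $m\to\infty$. Every cusp has the form $\gamma\infty$ with $\gamma$ $p$-integral, and $\theta|_1\gamma^{-1}\in\Theta$ does not vanish there. Thus $\Theta$ has no common zero on $\HH^*:=\HH\cup\mathbb{P}^1(F)$.

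Each element of $\Theta$ has finitely many translates under $\Gamma(1)$, and their common zeros form a closed subset of the compact space $\Gamma(1)\backslash\HH^*$. These closed sets have empty intersection, so finitely many $\theta_i\in\Theta$ already have no common zero. Let $M_1$ be a common level for them, prime to $p$.

By Baily and Borel \cite{BB}, the graded algebra $\bigoplus_k\MM_k(\Gamma)$ is finitely generated and the associated projective variety is $\Gamma\backslash\HH^*$. The $\theta_i$ have no common zero on it. By the Nullstellensatz, the ideal they generate contains every form of sufficiently large weight.
\end{proof}

\subsection{Rankin products}
For a test function $\varphi$ on $K$ and a modular form $g$, define for large $\kappa$
$$
S_\kappa(\varphi):=\ssum_{x\in K}\varphi(x)\,x^{-\kappa\Sigma},\qquad\qquad S_\kappa(\varphi,g):=\ssum_{x\in K}\varphi(x)\,a_g(x\bar x)\,x^{-\kappa\Sigma}.
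$$
Both will be compared with the nonzero number $V_\kappa:=C_\kappa Z_\kappa(2z)^{\kappa\Sigma}\rho^{-\kappa}$.

\begin{lemm}\label{TwoLimits}
Let $\varphi$ be a standard test function on $K$, let $M_0$ be prime to $p$ and let $\xi$ be a primitive character of $(\OO/\ff_1)^*$. If $j$ is a sufficiently large multiple of $p-1$, then for every $g\in\MM_{j+1}(M_0,\xi)$
$$
\frac{S_\kappa(\varphi)}{V_\kappa}\ \longrightarrow\ \varphi(0),\qquad\qquad\frac{\rho^\kappa S_\kappa(\varphi,g)}{V_\kappa}\ \longrightarrow\ a_g(0)\,\varphi(0).
$$
\end{lemm}
\begin{proof}
The test function $\phi(c,d):=\varphi\big((cz+d)/(2z)\big)$ is standard by \eqref{lattice}, and $S_\kappa(\varphi)=(2z)^{\kappa\Sigma}G_\kappa(z;\phi)$. Since $\Omega_p^{\kappa\Sigma}\to1$, the first limit follows from Lemmas \ref{Eisenstein} and \ref{qexp}.

Let $\varphi_i$ be standard test functions defining the series $\theta_i$ of Lemma \ref{Division}, and put
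$$
\Psi_i\big(v(x,y)\big):=\varphi(x)\varphi_i(y).
$$
These are standard test functions on $\Mat_2(F)$. Choose a multiple $M$ of $M_0M_1$ adapted to all of them. Note that $M$ does not depend on $j$. Take $j$ so large that it is regular for $M$ and that Lemma \ref{Division} applies to the kernel of $\xi$ in $\Gamma(M;\ff_1)$. Then $g=\sum_i\theta_ig_i$ with $g_i$ of weight $j$ for that kernel. The $\theta_i$ are invariant under $\Gamma(M;\ff_1)$, so after projecting to the $\xi$-eigenspace we may assume $g_i\in\MM_j(M,\xi)$. Comparing coefficients,
$$
a_g(x\bar x)=\sum_i\sum_{y\in K}\varphi_i(y)\,a_{g_i}(x\bar x-y\bar y),\qquad\qquad a_g(0)=\sum_i\varphi_i(0)\,a_{g_i}(0).
$$
Pairs with $x=0$ and $y\ne0$ have $a_{g_i}(x\bar x-y\bar y)=0$. Hence \eqref{seesaw} and \eqref{Phi} give
$$
S_\kappa(\varphi,g)=(2z)^{\kappa\Sigma}\sum_i\Phi_\kappa(z,z;g_i,\Psi_i).
$$
By Proposition \ref{Dominant} and Lemma \ref{qexp},
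$$
\frac{\rho^{2\kappa}\,\Phi_\kappa(z,z;g_i,\Psi_i)}{C_\kappa Z_\kappa}\ \longrightarrow\ a_{g_i}(0)\,\varphi(0)\,\varphi_i(0).
$$
Summing over $i$ gives the second limit.
\end{proof}

We now take $g$ to be an Eisenstein series.

\begin{prop}\label{Limit}
If $j$ is a sufficiently large multiple of $p-1$, then
$$
\rho^\kappa\,\frac{L(0,\lambda_{\kappa,j})}{L(\kappa-j,\chi)}\ \longrightarrow\ 2^{-n}L(-j,\chi\varepsilon),
$$
where $\lambda_{\kappa,j}$ and $\rho$ were defined in \eqref{lambda} and \eqref{rho}.
\end{prop}
\begin{proof}
For an integral ideal $\mathfrak{m}$ of $F$ put $\varsigma(\mathfrak{m}):=\sum_{\mathfrak{r}\mid\mathfrak{m}}\chi\varepsilon(\mathfrak{r})\N\mathfrak{r}^j$. The character $\chi\varepsilon$ is totally odd, and $j+1\ge3$ is odd. For each integral ideal $\fc$ we thus have the Eisenstein series of weight $j+1$
$$
g_\fc(\tau):=2^{-n}L(-j,\chi\varepsilon)+\sum_{m\in\fc,\ m\gg0}\varsigma(m\fc^{-1})\,\e(m\tau)
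$$
(see \cite[Prop.\ 3.4]{Sh} and \cite[Prop.\ 2.1]{DDP}). Let $\ff'$ be the conductor of $\chi\varepsilon$. Under the matrices of determinant $1$ in $\mt{\OO}{(\fc\fd)^{-1}}{\ff'\fc\fd}{\OO}$, the form $g_\fc$ transforms through the character of $(\OO/\ff')^*$ associated with $\chi\varepsilon$, evaluated at a diagonal entry. As $\varepsilon$ is unramified above $p$, the $p$-part of $\ff'$ is $\ff_1$. Hence, if $\fc$ is prime to $p$, then $g_\fc\in\MM_{j+1}(M_0,\xi)$ with $M_0$ prime to $p$ and $\xi$ primitive modulo $\ff_1$. Neither $M_0$ nor $\xi$ depends on $j$.

Consider the sum over the nonzero integral ideals of $K$
$$
\mathcal{R}_\kappa:=\sum_\fa\psi_\kappa(\fa)^{-1}\,\varsigma(\N_{K/F}\fa).
$$
Let $\fb$ run over integral ideals prime to $p$ representing the ideal classes of $K$, and let $\varphi_\fb$ be the characteristic function of $\fb$. It is standard. Writing $\fa=x\fb^{-1}$ with $x\in\fb$, and using \eqref{psi}, we find
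\begin{align*}
[\OO_K^*:\OO^*]\,\mathcal{R}_\kappa&=\sum_\fb\psi_\kappa(\fb)\,S_\kappa(\varphi_\fb,g_{\N_{K/F}\fb}),\\
[\OO_K^*:\OO^*]\,L(0,\psi_\kappa^{-1})&=\sum_\fb\psi_\kappa(\fb)\,S_\kappa(\varphi_\fb).
\end{align*}
Since $\psi_\kappa(\fb)\to1$ and $\varphi_\fb(0)=1$, Lemma \ref{TwoLimits} gives, for large $j$,
\begin{equation}\label{ratio}
\frac{\rho^\kappa\,\mathcal{R}_\kappa}{L(0,\psi_\kappa^{-1})}\ \longrightarrow\ \frac{h_K\cdot2^{-n}L(-j,\chi\varepsilon)}{h_K}=2^{-n}L(-j,\chi\varepsilon).
\end{equation}

It remains to compute the Euler product of $\mathcal{R}_\kappa$. For a prime $\fq$ of $F$ put $t:=\chi\varepsilon(\fq)\N\fq^j$, and define $X$ and $Y$ by
$$
(1-XT)(1-YT)=\prod_{\fQ\mid\fq}\big(1-\psi_\kappa(\fQ)^{-1}T^{f_\fQ}\big),
$$
where $f_\fQ$ is the residue degree of $\fQ$ over $\fq$. By \eqref{psi}, $XY=\varepsilon(\fq)\N\fq^{-\kappa}$. By Rankin's identity, the Euler factor of $\mathcal{R}_\kappa$ at $\fq$ is
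$$
\frac{1-tXY}{(1-X)(1-Y)(1-tX)(1-tY)}.
$$
We compare it with the factor at $\fq$ of
$$
\mathcal{R}'_\kappa:=\frac{L(0,\psi_\kappa^{-1})\,L(0,\lambda_{\kappa,j})}{L(\kappa-j,\chi)}.
$$
If $\fq$ is unramified in $K$, then $\chi$, $\chi\varepsilon$ and $\chi_K$ are all ramified or all unramified at $\fq$, and the two factors agree. Suppose $\fq\OO_K=\fQ^2$. Then $XY=0$, and $\chi_K$ is unramified at $\fQ$ if and only if $\chi$ or $\chi\varepsilon$ is unramified at $\fq$. The factors again agree, unless $\chi$ is unramified at $\fq$. In that case $t=0$, and $\mathcal{R}'_\kappa$ has the additional factor
$$
\frac{1-\chi(\fq)\N\fq^{j-\kappa}}{1-\chi(\fq)\N\fq^j\,\psi_\kappa(\fQ)^{-1}}.
$$
This tends to $1$, since $\fq\nmid p$ and $\chi(\fq)\N\fq^j\ne1$. There are finitely many such $\fq$, so $\mathcal{R}'_\kappa/\mathcal{R}_\kappa\to1$. The proposition follows from \eqref{ratio}.
\end{proof}

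\subsection{End of proof of Theorem \ref{Main}}
Fix $j$ as in Proposition \ref{Limit}, and write $\lambda:=\lambda_{\kappa,j}$ and $b:=\kappa-j$. By \S\ref{Weights}, $\lambda$ tends uniformly to $\chi_K\N^j=\chi_K\langle\N\rangle^j$ on the ray class group modulo $\mathfrak{C}p^\infty$. As $\mu_\Sigma$ is bounded and $\Omega_p^{\kappa\Sigma}\to1$, the left-hand side of \eqref{Katzint} tends to $L_\Sigma(-j,\chi_K)$.

On the right-hand side, $\pi/\mathrm{Im}\,\sigma(\vartheta)=2\pi i/\sigma(2\vartheta)$. Since $\kappa$ and $b$ are even, \eqref{rho} gives
$$
\frac{\pi^{nj}\,\Gamma(b)^n}{(\mathrm{Im}\,\vartheta)^{j\Sigma}\,\Omega^{\kappa\Sigma}}=\rho^\kappa\,(2\vartheta)^{b\Sigma}\,C_b^{-1}.
$$
By \eqref{FE} and \eqref{constants},
$$
\frac{(2\vartheta)^{b\Sigma}\,L(b,\chi)}{\sqrt D\,C_b}=2^{-n}\fg(\chi)\,u_\chi^{-b}\,\N\ff_1^{-b}\,L(1-b,\chi^{-1}).
$$
By \eqref{Wp}, \eqref{psi} and $\N\fF=\N\ff_1$,
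$$
W_p(\lambda)\,\N\ff_1^{-b}=W_p(\chi_K)\,\psi_\kappa(\bar\fF)^{-1}.
$$
The right-hand side of \eqref{Katzint} is therefore equal to
\begin{equation}\label{final}
2^nc_\chi\cdot\psi_\kappa(\bar\fF)^{-1}u_\chi^{-b}\cdot E_p(\lambda)\cdot\rho^\kappa\frac{L(0,\lambda)}{L(b,\chi)}\cdot L(1-b,\chi^{-1}).
\end{equation}

We take the limit of each factor. The ideal $\bar\fF$ is prime to $\Sigma_p$ and $p-1$ divides $j$, so $\psi_\kappa(\bar\fF)^{-1}u_\chi^{-b}\to u_\chi^j=\langle u_\chi\rangle^j$. For $\fP\in\Sigma_p$ we have $\psi_\kappa(\bar\fP)\to1$, and hence $\psi_\kappa(\fP)\to0$ by \eqref{psi}. Thus
$$
E_p(\lambda)\ \longrightarrow\ \prod_{\fp\mid p}\big(1-\chi(\fp)\N\fp^j\big)=\prod_{\fp\mid p}\big(1-\chi\varepsilon(\fp)\N\fp^j\big).
$$
By Proposition \ref{Limit} and \eqref{DRint}, the product of $E_p(\lambda)$ with the next factor in \eqref{final} tends to $2^{-n}L_p(-j,\chi\varepsilon\omega)$. The last factor tends to $L_p(1+j,\chi^{-1})$ by \eqref{DRlim}. Altogether,
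$$
L_\Sigma(-j,\chi_K)=c_\chi\,\langle u_\chi\rangle^j\,L_p(-j,\chi\varepsilon\omega)\,L_p(1+j,\chi^{-1}).
$$
This is \eqref{factorization} at $s=-j$. It holds for every sufficiently large multiple $j$ of $p-1$, and these points $s$ are dense in $\Z_p$. Both sides of \eqref{factorization} are continuous outside $\{0,1\}$, so the theorem follows.\qed

\begin{thebibliography}{DDP}

\bibitem[BB]{BB} W. L. Baily and A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. \textbf{84} (1966), 442--528.

\bibitem[BH]{BH} A. Betina and M.-L. Hsieh, \emph{CM congruence and trivial zeros of the Katz $p$-adic $L$-functions for CM fields}, arXiv:2202.07286.

\bibitem[Bo]{Bo} R. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. \textbf{132} (1998), 491--562.

\bibitem[Br]{Br} A. Brumer, \emph{On the units of algebraic number fields}, Mathematika \textbf{14} (1967), 121--124.

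\bibitem[BS1]{BS1} K. B\"uy\"ukboduk and R. Sakamoto, \emph{On the non-critical exceptional zeros of Katz $p$-adic $L$-functions for CM fields}, arXiv:1904.01644.

\bibitem[BS2]{BS2} K. B\"uy\"ukboduk and R. Sakamoto, \emph{$\mathcal{L}$-invariants, $p$-adic heights and factorization of $p$-adic $L$-functions}, arXiv:2006.02264.

\bibitem[CN]{CN} P. Cassou-Nogu\`es, \emph{Valeurs aux entiers n\'egatifs des fonctions z\^eta et fonctions z\^eta $p$-adiques}, Invent. Math. \textbf{51} (1979), 29--59.

\bibitem[CD]{CD} P. Charollois and S. Dasgupta, \emph{Integral Eisenstein cocycles on $\mathrm{GL}_n$, I: Sczech's cocycle and $p$-adic $L$-functions of totally real fields}, Camb. J. Math. \textbf{2} (2014), 49--90.

\bibitem[Co1]{Co1} P. Colmez, \emph{R\'esidu en $s=1$ des fonctions z\^eta $p$-adiques}, Invent. Math. \textbf{91} (1988), 371--389.

\bibitem[Co2]{Co2} P. Colmez, \emph{Fonctions z\^eta $p$-adiques en $s=0$}, J. Reine Angew. Math. \textbf{467} (1995), 89--107.

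\bibitem[DDP]{DDP} S. Dasgupta, H. Darmon and R. Pollack, \emph{Hilbert modular forms and the Gross--Stark conjecture}, Ann. of Math. \textbf{174} (2011), 439--484.

\bibitem[DR]{DR} P. Deligne and K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. \textbf{59} (1980), 227--286.

\bibitem[Gr]{Gr} B. Gross, \emph{On the factorization of $p$-adic $L$-series}, Invent. Math. \textbf{57} (1980), 83--95.

\bibitem[HT]{HT} H. Hida and J. Tilouine, \emph{Anti-cyclotomic Katz $p$-adic $L$-functions and congruence modules}, Ann. Sci. \'Ecole Norm. Sup. \textbf{26} (1993), 189--259.

\bibitem[Ka]{Ka} N. Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. \textbf{49} (1978), 199--297.

\bibitem[Se]{Se} J.-P. Serre, \emph{Formes modulaires et fonctions z\^eta $p$-adiques}, in Modular functions of one variable III, Lecture Notes in Math. \textbf{350}, Springer, 1973, 191--268.

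\bibitem[Sh]{Sh} G. Shimura, \emph{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. \textbf{45} (1978), 637--679.

\bibitem[Sp]{Sp} M. Spiess, \emph{Shintani cocycles and the order of vanishing of $p$-adic Hecke $L$-series at $s=0$}, Math. Ann. \textbf{359} (2014), 239--265.

\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985), 173--242.

\bibitem[We]{We} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964), 143--211.

\bibitem[Za]{Za} D. Zagier, \emph{Modular forms associated to real quadratic fields}, Invent. Math. \textbf{30} (1975), 1--46.

\end{thebibliography}
\end{document}
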